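# Weakly $n$-harmonic maps into arbitrary closed manifolds are continuous

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weakly $n$-harmonic map from an $n$-dimensional Riemannian manifold, $n\ge3$, into a closed Riemannian manifold is locally $C^{1,\gamma}$. The same holds for weak solutions of the $n$-dimensional $H$-system with bounded $H$. This extends the two-dimensional regularity theorems of Hélein and Rivière for these equations to all dimensions.

## 1. Introduction

Iagar and Moll [IM] study the regularity of rotationally symmetric $p$-harmonic maps $D^2\to S^2$ by passing to logarithmic coordinates. Behind their work lies a basic question: without symmetry or minimality, when must a critical point of $\int|du|^p$ be continuous?

On an $n$-dimensional domain, continuity is automatic for $p>n$. It fails for $p<n$, as $x/|x|$ shows. The remaining case is $p=n$.

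For $n=2$, Hélein [H] proved regularity for all closed targets. Rivière [R] extended this to conformally invariant problems, including the $H$-system with bounded $H$. For $n\ge3$ both statements are well-known open problems; see the survey [SS]. The best previous results known to us are as follows.

* **Special solutions or targets.** Minimizers are regular [HL], and isolated singularities are removable [DF]. Weakly $n$-harmonic maps into spheres [F, St, T] and compact homogeneous spaces [TW] are regular.
* **General targets.** Miśkiewicz, Petraszczuk and Strzelecki [MPS] proved continuity if $n$ is even and $u\in W^{n/2,2}$. Martino and Schikorra [MS1] proved it if $du$ lies in the Lorentz space $L^{(n,2)}\subsetneq L^n$.
* **$H$-systems.** Continuity was known under extra assumptions. Examples are constant $H$ [MY], bounded solutions with continuous $H$ [FKLV], extra regularity [MPS, MS1], and bounded distortion [BD].
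* **An obstruction.** Rivière's theorem on antisymmetric potentials is false for the $n$-Laplacian when $n\ge3$ [MS2, Sch].

We solve both problems in the natural class $W^{1,n}$.

Let $N$ be a smooth closed submanifold of $\mathbb R^K$, or $\mathbb R^K$ itself. Let $\Pi(y)$ be the orthogonal projection onto $T_yN$. For a linear map $\alpha$, let $J(\alpha)=|\wedge^2\alpha|$ be the Euclidean norm of its $2\times2$ minors.

**Theorem 1.** *Let $(X,g)$ be a smooth Riemannian manifold of dimension $n\ge3$. Suppose that $u\in W^{1,n}_{\rm loc}(X,N)$ satisfies*
$$\int_X|du|^{n-2}\,du\cdot d(\Pi(u)\varphi)=\int_X\tau\cdot\varphi\qquad\text{for all }\varphi\in C_c^\infty(X,\mathbb R^K),\tag{1}$$
*where*
$$|\tau|\le\Lambda_0|du|^{n-2}J(du)+f_0,\qquad 0\le f_0\in L^{p_0}_{\rm loc},\quad p_0>1 .$$
*Then $u$ is locally Hölder continuous. If $f_0=0$, then $u\in C^{1,\gamma}_{\rm loc}$ for some $\gamma>0$.*

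**Corollary 2.** *For $n\ge3$, the following $W^{1,n}$ maps on $n$-dimensional domains are locally $C^{1,\gamma}$:*

1. *weakly $n$-harmonic maps into any closed Riemannian manifold;*
2. *weak solutions, with values in $\mathbb R^{n+1}$, of $-\operatorname{div}(|\nabla u|^{n-2}\nabla u)=H(x,u)\,u_{x_1}\times\dots\times u_{x_n}$, for any bounded Borel function $H$;*
3. *critical points of $\frac1n\int|du|^n+\int u^*\varpi$, for any smooth $n$-form $\varpi$ on a closed target.*

Indeed, $\tau=0$ in the first case. In the other two, $|\tau|\le C|\wedge^ndu|\le C|du|^{n-2}J(du)$. Thus, for $n\ge 2$ and $p>1$, weakly $p$-harmonic maps into closed targets are always continuous if and only if $p\ge n$.

**Idea of the proof.** In a Coulomb gauge the right-hand side of the equation is bounded by an integrable function $h$. We prove decay of $\int_{B_r}h$ directly, without Hardy spaces.

An $L^1$ bound on the $n$-Laplacian does not control the $n$-energy, because of the profiles $\xi\log|y-x|$. These profiles have rank one, so $J$ vanishes on them. The curvature of $u^*TN$ is bounded by $CJ(du)$, a fact that is lost for general antisymmetric potentials.

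In §§5–6 we show that the deviation from logarithmic profiles around any fixed centre is summable over all scales. In §7 we sum over centres.

**Borrowed techniques.** Coulomb gauges were used for these problems in [H, R, W, MPS, MS1]. Estimates below the natural exponent come from [IS, L]. Lemma 5 adapts Lewis's Lipschitz truncation argument [L] to shifted growth functions of the kind used in [DE]. Lemma 6 is in the spirit of [KM, MS1], and Lemma 9 uses the method of [CP].

## 2. Reduction to a first-order system

We identify $\mathbb R^K$-valued one-forms with vector fields, and put
$$S(\alpha)=|\alpha|^{n-2}\alpha,\qquad S_g(\alpha)=\sqrt{\det g}\,|\alpha|_g^{n-2}\alpha g^{-1},\qquad n'=\tfrac n{n-1}.$$
The average of $f$ over a ball $B$ is $\langle f\rangle_B$, and $\lambda B$ is the concentric dilate. For a domain $O$, put
$$I_Of(x)=\int_O\operatorname{dist}(x,y)^{1-n}f(y)\,dy.$$

**Definition.** Fix $\Lambda\ge1$. An *$\varepsilon$-system* on a ball $B_0\subset\mathbb R^n$ of radius $r_0$ consists of a metric $g$, an $\mathbb R^K$-valued one-form $\alpha$, and functions $\omega,f_0\ge0$. With
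$$U=|\alpha|+\omega,\qquad h=\omega|\alpha|^{n-1}+|\alpha|^{n-2}J(\alpha),\qquad d\mu=(h+f_0)\,dy,$$
we require the following, derivatives being distributional.

* **(S1)** $|d\alpha|\le\Lambda\omega|\alpha|$.
* **(S2)** $|\operatorname{div}S_g(\alpha)|\le\Lambda(h+f_0)$.
* **(S3)** For each ball $B\subset B_0$, we have $\omega\le\Lambda\langle\omega\rangle_B+\Lambda I_B(J(\alpha)+\omega^2)$ a.e. in $\frac12B$.
* **(S4)** $\|U\|_{L^n}$, $\|f_0\|_{L^1}$ and $\sup(|g-\mathrm{Id}|+r_0|\nabla g|)$ are at most $\varepsilon$.

These conditions pass to smaller balls. They are invariant under rescaling, with $\alpha,\omega$ of weight $1$ and $f_0$ of weight $n$.

**Lemma 3.** *Let $u$ be as in Theorem 1 and let $\varepsilon>0$. Every point has a coordinate ball carrying an $\varepsilon$-system with $|\alpha|=|du|$ and $f_0\in L^{p_0}$. The constant $\Lambda$ depends only on $n,N,\Lambda_0$.*

*Proof.* Use rescaled normal coordinates, so that $\|du\|_{L^n}$, $\|f_0\|_{L^1}$ and $\|g-\mathrm{Id}\|_{C^1}$ are as small as we wish on $B_2$. If $N=\mathbb R^K$, take $\alpha=du$ and $\omega=0$.

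Otherwise write $\Pi=\Pi(u)$ and $\Omega=(2\Pi-\mathrm{Id})\,d\Pi$. This form is antisymmetric, and
$$d\varphi+\Omega\varphi=\Pi\,d(\Pi\varphi)+\Pi^\perp d(\Pi^\perp\varphi),\qquad d\Omega+\Omega\wedge\Omega=d\Pi\wedge d\Pi .$$
The curvature is the pullback of a fixed two-form on $N$, so it is bounded by $CJ(du)$. Differentiating $\Pi\,du=du$ gives $\Omega\wedge du=0$. Equation (1) becomes
$$\int S_g(du)\cdot(d\varphi+\Omega\varphi)\,dy=\int\tau\cdot\varphi\,\sqrt{\det g}\,dy.\tag{2}$$
By mollification, this holds for compactly supported $\varphi\in W^{1,n}\cap L^\infty$.

Uhlenbeck's theorem [U2] states that a smooth $SO(K)$-connection on $\overline{B_1}$ with small curvature in $L^{n/2}$ is gauge equivalent to a coclosed one. The $W^{1,n/2}$ norm of the new connection form is at most a constant times the $L^{n/2}$ norm of the curvature.

Smooth $N$-valued maps are dense in $W^{1,n}(B_1,N)$ [SU]. Apply the theorem to the connections $\Omega_i$ of smooth maps $u_i\to u$. The resulting forms $\Theta_i$ are bounded in $W^{1,n/2}\subset L^n$. The gauges $P_i$ are bounded in $W^{1,n}$, since $dP_i=P_i\Theta_i-\Omega_iP_i$. Along a subsequence, $\Theta_i$ converges in $L^2$ and $P_i$ converges a.e. We obtain $P\in W^{1,n}(B_1,SO(K))$ such that $\Theta=P^TdP+P^T\Omega P$ satisfies
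$$d^*\Theta=0,\qquad\|\Theta\|_{L^n}\le C\|du\|_{L^n}^2,\qquad|d\Theta|\le C(J(du)+|\Theta|^2).$$

Put $\alpha=P^Tdu$ and $\omega=|\Theta|$. Then $J(\alpha)=J(du)$ and $d\alpha=-\Theta\wedge\alpha$, which gives (S1). Testing (2) with $P\varphi$ gives (S2).

For (S3), note that $\Delta\Theta_j=\sum_i\partial_i(d\Theta)_{ij}$. Hence on $B$ the form $\Theta$ is the sum of a form bounded by $CI_B|d\Theta|$ and a form with harmonic components. Apply the mean value property to the latter, and use $\langle I_Bf\rangle_B\le C\inf_BI_Bf$ for $f\ge0$. ∎

**Exponents and constants.** For $0<\delta\le\frac12$ set
$$q=n-\delta,\qquad s=\frac q{n-1}\in(1,n').$$
For a ball $B=B(x,r)$ define
$$U_B=\langle U^q\rangle_B^{1/q},\qquad\Phi(B)=\Phi(x,r)=rU_B,\qquad D(B)=D(x,r)=r^n\langle h^{q/n}\rangle_B^{n/q}.$$
The quantities $\Phi$, $D$ and $\mu$ are scale invariant, and
$$D\le C\Phi^n,\qquad\Phi\le C\varepsilon.\tag{3}$$

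Constants $\bar C$ depend only on $n,K,\Lambda$. Constants $C$ may also depend on $\delta$, and subscripts show further dependence. We impose finitely many smallness conditions on $\delta$, each depending only on $n,K,\Lambda$. The number $\varepsilon$ is chosen last.

## 3. Two tools

Let $Z_T=(-T,T)\times S^{n-1}$, with the product metric and first coordinate $t$. In this section $O$ is a Euclidean ball or a cylinder $Z_T$.

The operator $I_O$ maps $L^1$ to $L^p$ for $p<n'$, and $L^n$ to $L^p$ for $p<\infty$. For $1<p<n$ it maps $L^p$ to $L^{np/(n-p)}$. In particular,
$$\|I_O(f_1f_2)\|_p\le C_{O,p}\|f_1\|_n\|f_2\|_p\qquad(n'<p<\infty).\tag{4}$$
Since $n\geq3$, the constant is uniform for $2\le p\le n$.

**Lemma 4.** *If $\beta\in L^n(O)$ is a one-form with $d\beta\in L^{n/2}$, then $\beta=dv+\zeta$, where $v\in W^{1,n}(O)$ and $|\zeta|\le C_OI_O|d\beta|$.*

*Proof.* On a bounded convex domain this is given by the homotopy operator of [IL].

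Cover $Z_T$ by two sets of the form $(-T,T)\times(\text{spherical cap})$. Each is diffeomorphic, with bounded distortion, to a convex domain. We get decompositions $\beta=dv_\pm+\zeta_\pm$ on them. The overlap is a connected Lipschitz domain because $n\ge3$. After adding a constant to $v_-$, the pointwise Poincaré inequality gives there
$$|v_+-v_-|\le C_OI_O(I_O|d\beta|)\le C_OI_O|d\beta|.$$
Patch $v_+$ and $v_-$ with a partition of unity. ∎

For $\ell\ge0$ define
$$\sigma(a)=(\ell+a)^{n-2}a,\qquad\psi(a)=(\ell+a)^{q-2}a^2,\qquad\psi_*=\psi\circ\sigma^{-1}.$$
If $|A|=\ell$, the standard inequalities for $S$ read
$$(S(A+\beta)-S(A))\cdot\beta\ge c_n\sigma(|\beta|)|\beta|,\qquad|S(A+\beta)-S(A)|\le\bar C\sigma(|\beta|).\tag{5}$$

The function $\psi(a)$ is uniformly comparable to $\ell^{q-2}a^2+a^q$, and $a^q\le\psi(a)\le\sigma(a)^s$. Moreover $\psi/\sigma$ increases and $\psi/\sigma^2$ decreases. Hence
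$$\psi_*(y)\le y^s,\qquad\psi_*(\lambda y)\le\max(\lambda,\lambda^2)\psi_*(y).\tag{6}$$
Separating the cases $y\le\gamma\sigma(a)$ and $y>\gamma\sigma(a)$ gives
$$y\,a(\ell+a)^{-\delta}\le\gamma\psi(a)+\gamma^{-1}\psi_*(y)\qquad(0<\gamma\le1).\tag{7}$$

Call $\varphi:\overline O\to\mathbb R^K$ *admissible* if it is Lipschitz and constant on each component of $\partial O$. Write $\Sigma\sim H$ if $\int_O(\Sigma-H)\cdot d\varphi=0$ for all admissible $\varphi$. On cylinders this relation passes to shorter cylinders.

**Lemma 5.** *Let $z\in W^{1,n}(O)$ have constant trace on each boundary component. Suppose that $\Sigma,H\in L^s(O)$, that $\Sigma\sim H$, and that $\Sigma\cdot dz\ge c_n\sigma(|dz|)|dz|$. Then*
$$\int_O\psi(|dz|)\le\bar C\int_O\psi_*(\delta|\Sigma|+|H|),$$
*with $\bar C$ independent of $O$, $\ell$ and $\delta$.*

*Proof.* Assume $dz\not\equiv0$. Extend $z$ by its boundary constants to $\mathbb R^n$ or to $\mathbb R\times S^{n-1}$. Both spaces are doubling and satisfy the $L^1$ Poincaré inequality. Let $\mathcal M$ be the maximal function of $|dz|$. The maximal theorem in $L^2$ and $L^q$ gives
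$$\int\psi(\mathcal M)\le\bar C\int\psi(|dz|).\tag{8}$$

At Lebesgue points, the usual telescoping argument gives
$$|z(x)-z(y)|\le\bar C\operatorname{dist}(x,y)(\mathcal M(x)+\mathcal M(y)).$$
Suppose $x\in O$ has distance $\rho$ from a component of the complement of $O$ on which $z=c$. That component fills a fixed fraction of $B(x,2\rho)$, so also $|z(x)-c|\le\bar C\rho\mathcal M(x)$.

Let $G_\lambda$ be the set of Lebesgue points of $z$ in $O$ where $\mathcal M\le\lambda$. If $G_\lambda\neq\emptyset$, then $z$ is $\bar C\lambda$-Lipschitz on $G_\lambda\cup O^c$. (On a cylinder, comparison with one point of $G_\lambda$ shows that the two boundary constants differ by at most $2\bar C\lambda T$.) A Lipschitz extension is admissible, and its differential equals $dz$ a.e. on $G_\lambda$. Testing with it gives
$$\int_{G_\lambda}(\Sigma-H)\cdot dz\le\bar C\lambda\int_{O\setminus G_\lambda}|\Sigma-H|.$$
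This is trivially true if $G_\lambda=\emptyset$.

Multiply by $\delta(\ell+\lambda)^{-1-\delta}$ and integrate over $\lambda>0$. Fubini's theorem applies because $(1-\delta)s'=q$. Since $\int_0^a\lambda(\ell+\lambda)^{-1-\delta}d\lambda\le2a(\ell+a)^{-\delta}$, we obtain
$$\mathcal I:=\int_O(\ell+\mathcal M)^{-\delta}\sigma(|dz|)|dz|\le\bar C\int_O(\delta|\Sigma|+|H|)\,\mathcal M(\ell+\mathcal M)^{-\delta}.$$
Splitting according to whether $|dz|\ge\gamma\mathcal M$ gives $\int\psi(|dz|)\le\gamma^{-1}\mathcal I+\gamma^2\int\psi(\mathcal M)$. By (8), a small fixed $\gamma$ yields $\int\psi(|dz|)\le\bar C\mathcal I$. Now apply (7) with $a=\mathcal M$, and absorb using (8) again. ∎

## 4. Comparison with the homogeneous system

We use Uhlenbeck's regularity theorem [U1]. If $v_0\in W^{1,n}(B_r,\mathbb R^K)$ solves $\operatorname{div}S(dv_0)=0$, then for some $\gamma_0(n,K)>0$ and all $\rho\le r/2$,
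$$\sup_{B_{r/2}}|dv_0|+(r/\rho)^{\gamma_0}\operatorname*{osc}_{B_\rho}dv_0\le\bar C\langle|dv_0|^n\rangle_{B_r}^{1/n}.\tag{9}$$

**Lemma 6.** *There is $C_0=C_0(n,K,\Lambda)\geq1$ such that, for small $\varepsilon$, every $\varepsilon$-system on a ball $B$ of radius $r$ satisfies*
$$\big\langle(U-C_0U_B)_+^q\big\rangle_{\frac14B}^{1/q}\le C_0(\delta+\varepsilon)^{\frac1{n-1}}U_B+Cr^{-1}\mu(B)^{\frac1{n-1}}.$$

*Proof.* Take $B=B_1$. By Lemma 4, (S1) and (4), we have $\alpha=dv+\zeta$ with $\|\zeta\|_q\le\bar C\varepsilon U_B$.

Choose $\rho\in(\frac12,1)$ such that $v\in W^{1,q}(\partial B_\rho)$ and $\|dv\|_{L^q(\partial B_\rho)}\le\bar CU_B$. Let $v_0$ minimize the $n$-energy in $B_\rho$ with the trace of $v$. The embedding $W^{1,n-1/2}(S^{n-1})\subset W^{1-1/n,n}(S^{n-1})$ gives $\|dv_0\|_n\le\bar CU_B$. By (9), $|dv_0|\le\bar CU_B$ on $\frac14B$.

Let $H_1$ be the gradient of the Newtonian potential of $1_B\operatorname{div}S_g(\alpha)$. Then $S_g(\alpha)-H_1$ is divergence free in $B$, and $\|H_1\|_{L^s(B)}\le C\mu(B)$. On $B_\rho$ we therefore have
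$$\Sigma:=S(dv)-S(dv_0)\ \sim\ H:=S(dv)-S_g(\alpha)+H_1.$$
Here $\|\Sigma\|_s\le\bar CU_B^{n-1}$ and $\|H\|_s\le\bar C\varepsilon U_B^{n-1}+C\mu(B)$. Lemma 5 with $\ell=0$ and $z=v-v_0$ gives
$$\|dv-dv_0\|_{L^q(B_\rho)}^{n-1}\le\bar C(\delta+\varepsilon)U_B^{n-1}+C\mu(B).$$
Finally, (S3) gives $\omega\le\bar CU_B+\bar CI_B(U^2)$ on $\frac12B$, and $\|I_B(U^2)\|_q\le\bar C\varepsilon U_B$ by (4). ∎

Fix $\kappa=(32\sqrt n\,C_0)^{-1}$. For $\delta$ and $\varepsilon$ small in terms of $n,K,\Lambda$, Lemma 6 gives
$$\Phi(\kappa B)\le\tfrac14\Phi(B)+C_1\mu(B)^{\frac1{n-1}},\tag{10}$$
where $C_1$ depends also on $\delta$. By iteration,
$$\sup_{r\le R}\Phi(x,r)^{n-1}\le C\big(\Phi(x,R)^{n-1}+\mu(B(x,R))\big).\tag{11}$$

## 5. A linear estimate on necks

Suppose that $\operatorname{div}(S(\alpha)+E)=f\in L^1$ on a cylinder. Let $F(t)\in\mathbb R^K$ be the average of $(S(\alpha)+E)(\partial_t)$ over $\{t\}\times S^{n-1}$. This *flux* is absolutely continuous, and $F'(t)$ is the spherical average of $f$.

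The next lemma compares $S(\alpha)$ with the rank-one form $F(0)\,dt$. It is essential that the error is linear in $\|f\|_1$.

**Lemma 7.** *For each sufficiently small $\delta$ there are integers $3\le T<L$ and $\varepsilon_1>0$ with the following property. Let $\alpha,\omega\in L^n(Z_L)$, $\omega\geq0$, $E\in L^s(Z_L)$ and $f\in L^1(Z_L)$ satisfy*
$$|d\alpha|\le\Lambda\omega|\alpha|,\qquad\operatorname{div}(S(\alpha)+E)=f,\qquad\|\omega\|_n\le\varepsilon_1.$$
*Put $\Sigma=S(\alpha)-F(0)\,dt$ and*
$$G=\|E\|_{L^s(Z_L)}+\int_{Z_L}\big(|f|+\omega|\alpha|^{n-1}+|F(0)|\,\omega^n\big).$$
*Then*
$$\|\Sigma\|_{L^s(Z_1)}\le\frac1{8T}\|\Sigma\|_{L^s(Z_T)}+\frac1{8L}\|\Sigma\|_{L^s(Z_L)}+CG.$$

*Proof.* Assume $\varepsilon_1\le1$. Define $\xi\in\mathbb R^K$ by $|\xi|^{n-2}\xi=F(0)$, and put
$$\ell=|\xi|,\qquad\beta=\alpha-\xi\,dt,\qquad Y(j)=\int_{Z_j}\psi(|\beta|).$$
By (5), $|\Sigma|$ is comparable to $\sigma(|\beta|)$. Hence $Y(L)\le\bar C\|\Sigma\|_{L^s(Z_L)}^s$.

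If $\varphi$ is admissible with boundary values $c_\pm$, integration by parts gives
$$\int_{Z_L}(\Sigma+E)\cdot d\varphi=-\int_{t>0}f\cdot(\varphi-c_+)-\int_{t<0}f\cdot(\varphi-c_-).$$
Since $s'>n$, the right side is bounded by $C_L\|f\|_1\|d\varphi\|_{s'}$. By the Hahn–Banach theorem there is $H$ with
$$\Sigma\sim H\ \text{ on }Z_L,\qquad\|H\|_s\le C_LG.\tag{12}$$

**Step 1: decay of $Y$.** Write $\beta=dv+\zeta$ on $Z_L$ by Lemma 4. We claim that
$$\int_{Z_L}\psi(|\zeta|)\le C_L(\varepsilon_1^2Y(L)+G^s).\tag{13}$$
We have $|d\beta|\le\Lambda(3\omega|\beta|+\ell k)$, where $k=2\omega1_{\{|\beta|<\ell/2\}}$. By (4) with $p=2$ and $p=q$, the first term contributes at most $C_L\varepsilon_1^2Y(L)$.

For the second term assume $\ell>0$. Then $\|k\|_n\le2$ and $\|k\|_1\le\bar C\ell^{1-n}G$. Fix $s_1\in(s,n')$ and write $I=I_{Z_L}$. For $p\in\{2,q\}$,
$$\int(Ik)^p\le\|Ik\|_{s_1}^s\,\big\|(Ik)^{p-s}\big\|_{s_1/(s_1-s)}\le C_L\|k\|_1^s.$$
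Thus $\int\psi(\ell Ik)\le C_L\ell^q(\ell^{1-n}G)^s=C_LG^s$. This proves (13).

Fix an integer $1\le j<L$. Let $z=v$ on $Z_j$. On each component of $Z_{j+1}\setminus Z_j$ let $z=c+(j+1-|t|)(v-c)$, where $c$ is the mean of $v$ on that component. Poincaré's inequality in $L^2$ and $L^q$ gives
$$\int_{Z_{j+1}\setminus Z_j}\psi(|dz|)\le\bar C\int_{Z_{j+1}\setminus Z_j}\psi(|dv|).$$

Put $\Sigma_z=S(\xi\,dt+dz)-S(\xi\,dt)$. Then $\Sigma_z\sim H+\Sigma_z-\Sigma$ on $Z_{j+1}$. On $Z_j$, for any $\gamma>0$,
$$|\Sigma_z-\Sigma|\le\bar C(\ell+|dz|+|\zeta|)^{n-2}|\zeta|\le\gamma\sigma(|dz|)+\bar C_\gamma\sigma(|\zeta|).$$
On the two end pieces, $|\Sigma_z-\Sigma|\le\bar C\sigma(|dz|)+\bar C\sigma(|\beta|)$.

Apply Lemma 5 and (6). The term $\bar C(\delta+\gamma)\int\psi(|dz|)$ is absorbed when $\delta$ and $\gamma$ are small, independently of $j$ and $L$. With (12) and (13) we obtain
$$Y(j)\le\bar C\big(Y(j+1)-Y(j)\big)+C_L(\varepsilon_1^2Y(L)+G^s).$$
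Add $\bar CY(j)$ to both sides and iterate. With $\vartheta=\bar C/(1+\bar C)<1$, this gives
$$Y(T)\le\big(\bar C\vartheta^{L-T}+C_L\varepsilon_1^2\big)\|\Sigma\|_{L^s(Z_L)}^s+C_LG^s.\tag{14}$$

**Step 2: linearization.** Rotate $\mathbb R^K$ so that $\xi=\ell e_1$. Let $\mathcal A$ multiply the $e_1\,dt$ component of a one-form by $n-1$ and fix the other components. Taylor's formula gives
$$|\Sigma-\ell^{n-2}\mathcal A\beta|\le\bar C(\ell+|\beta|)^{n-3}|\beta|^2\le\bar C\psi(|\beta|)^{1/s}.$$
We also have the pointwise bound
$$\ell^{n-2}\omega|\alpha|\le\bar C\big(\omega|\alpha|^{n-1}+\ell^{n-1}\omega^n+|\beta|^{n-1}\big).$$
This is clear if $|\alpha|\ge\ell/2$. Otherwise use $|\beta|>\ell/2$ and $\omega\le\omega^n+1$.

Apply Lemma 4 anew, on $Z_T$, to write $\beta=dv+\zeta$. Put $w=\ell^{n-2}v$. The last two bounds, together with $\|\zeta\|_s\le C_T\|d\beta\|_{L^1(Z_T)}$, give
$$\Sigma=\mathcal A\,dw+R,\qquad\|R\|_{L^s(Z_T)}\le C_T\big(Y(T)^{1/s}+G\big).$$
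Thus $\mathcal A\,dw\sim H-R$ on $Z_T$. Put $\mathcal E=\|H\|_s+\|R\|_s$.

On each component of $w$, the operator $\operatorname{div}\mathcal Ad$ equals $a\partial_t^2+\Delta_{S^{n-1}}$, with $a\in\{1,n-1\}$. By linear $L^s$ theory there is $w_1\in W_0^{1,s}(Z_T)$ with
$$\operatorname{div}\mathcal A\,dw_1=\operatorname{div}(H-R),\qquad\|dw_1\|_s\le C_T\mathcal E.$$
Then $w_2=w-w_1$ is a smooth solution of the homogeneous equation. Its spherical mean is affine in $t$. Testing with the admissible functions $te_i$ shows that the slope is at most $C_T\mathcal E$.

Let $w_3$ be $w_2$ minus its spherical mean, and let $y(t)=\int_{S^{n-1}}|w_3(t,\cdot)|^2$. The first nonzero eigenvalue of $S^{n-1}$ is $n-1\ge a$, so $y''\ge2y$. Interior estimates and Poincaré's inequality on spheres give $y(\pm(T-1))\le\bar C\|dw_2\|_{L^s(Z_T)}^2$. Compare $y$ with $\cosh(\sqrt2\,t)$ and use interior estimates again. This yields
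$$\|dw_3\|_{L^s(Z_1)}\le\bar Ce^{-T/2}\|dw_2\|_{L^s(Z_T)}.$$
Since $\|dw_2\|_{L^s(Z_T)}\le\|\Sigma\|_{L^s(Z_T)}+C_T\mathcal E$, we conclude that
$$\|\Sigma\|_{L^s(Z_1)}\le\bar Ce^{-T/2}\|\Sigma\|_{L^s(Z_T)}+C_TY(T)^{1/s}+C_{T,L}G.$$

Choose $T$ so that $\bar Ce^{-T/2}\le1/(8T)$, and insert (14). Then choose $L$ large, and finally $\varepsilon_1$ small, so that the coefficient of $\|\Sigma\|_{L^s(Z_L)}$ is at most $1/(8L)$. ∎

## 6. Summation over scales at one centre

**Proposition 8.** *Consider an $\varepsilon$-system on $B(x,R)$, with $\varepsilon$ small. Put $M=\mu(B(x,R))+\Phi(x,R)^{n-1}$. Then*
$$\int_0^RD(x,r)\,\frac{dr}r\le CM^{n'}.$$

*Proof.* Put $b=M^{1/(n-1)}\le C$. By (11), $\Phi(x,r)\le Cb$ for $r\le R$. By (3), any bounded range of $\log r$ contributes at most $CM^{n'}$ to the integral.

Make a linear change of variables, close to the identity, that turns $g(x)$ into the identity. Pass to a concentric ball of comparable size and rescale. Conditions (S1)–(S4) persist, with $\Lambda$ and $\varepsilon$ multiplied by dimensional constants; for (S3), cover $\frac12B$ by smaller balls. We may thus assume
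$$x=0,\quad R=1,\quad g(0)=\mathrm{Id},\quad\mu(B_1)\le CM,\quad\sup_{r\le1}\Phi(0,r)\le Cb.$$
The error $E=S_g(\alpha)-S(\alpha)$ satisfies $|E|\le C|y||\alpha|^{n-1}$.

Pass to the cylinder by the conformal coordinates $(t,y/|y|)$, where $t=-\log|y|$. We pull back $\alpha$, multiply $\omega$ by $|y|$, and multiply $h$ and $f=\operatorname{div}S_g(\alpha)$ by $|y|^n$. We keep the same names. By conformal invariance, (S1) and the equation $\operatorname{div}(S(\alpha)+E)=f$ hold on the cylinder, with $|E|\le Ce^{-t}|\alpha|^{n-1}$.

On $A_j=(j,j+1)\times S^{n-1}$, $j\ge0$, we have
$$\|U\|_{L^q(A_j)}\le Cb,\qquad\|E\|_{L^s(A_j)}\le Ce^{-j}M.$$
Also $\|f\|_1\le CM$ and $\|\omega\|_n\le C\varepsilon$. Consequently the fluxes $F_j=F(j)$ satisfy
$$|F_j|\le CM,\qquad\sum_j|F_{j+i}-F_j|\le CiM\quad(i\ge1).\tag{15}$$

**Step 1: the deviation from rank one.** Put $\Sigma_j=S(\alpha)-F_j\,dt$ and $X_j=\|\Sigma_j\|_{L^s(A_j)}$. Then $X_j\le CM$.

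Apply Lemma 7 centred at $t=j$, and sum over $L\le j\le j_0$. The terms $G$ sum to at most $CM$. By (15), so do the errors made in replacing $\Sigma_j$ by $\Sigma_i$ on nearby slabs $A_i$. Hence
$$\sum_{j=L}^{j_0}X_j\le\frac12\sum_{j=0}^{j_0+L}X_j+CM.$$
Since each $X_j\le CM$, letting $j_0\to\infty$ gives
$$\sum_jX_j\le CM.\tag{16}$$

Write $F_j=|\xi_j|^{n-2}\xi_j$ and $\beta_j=\alpha-\xi_j\,dt$. Every $2\times2$ minor of $\alpha$ involves a direction tangent to the sphere, where $\alpha$ and $\beta_j$ agree. So $J(\alpha)\le C|\alpha||\beta_j|$. By (5),
$$|\alpha|^{n-2}J(\alpha)\le C|\alpha||\Sigma_j|,\qquad|F_j|J(\alpha)\le C|\xi_j|^2|\Sigma_j|.\tag{17}$$
Put $J_j=\|J(\alpha)\|_{L^s(A_j)}$. Then $|F_j|J_j\le Cb^2X_j$. Also $J_j\le Cb^2$, because $2s\le q$.

**Step 2: the connection.** Let $1/p=1/s-1/n$, so that $n'<p\le q$. With $r_j=e^{-j}$, define in Euclidean variables
$$o_j=r_j\langle\omega^p\rangle_{B_{r_j}}^{1/p}\le Cb,\qquad W_j=r_j^2\langle J(\alpha)^s\rangle_{B_{r_j}}^{1/s}.$$
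Decomposing into annuli gives $W_j\le C\sum_{i\ge0}e^{-(n/s-2)i}J_{j+i}$. Here $n/s>n-1\ge2$. Moreover
$$|F_j|J_{j+i}\le Cb^2\big(X_{j+i}+|F_{j+i}-F_j|\big).$$
So (15) and (16) give $\sum_j|F_j|W_j\le Cb^2M$.

By (S3) and the mapping properties of $I_B$, for $k\ge1$,
$$o_{j+k}\le Ce^{-k}o_j+C_k(W_j+\varepsilon o_j).$$
Fix $k$ large and then $\varepsilon$ small, so that $o_{j+k}\le\frac12o_j+CW_j$. It follows that
$$|F_{j+k}|o_{j+k}\le\tfrac12|F_j|o_j+C|F_j|W_j+Cb|F_{j+k}-F_j|.$$
Taking finite sums, absorbing, and using $b\le C$, we obtain
$$\sum_j|F_j|o_j\le CbM.\tag{18}$$

**Step 3: conclusion.** On the cylinder, $|\alpha|^{n-1}\le|\Sigma_j|+|F_j|$. With (17) this gives $h\le CU|\Sigma_j|+|F_j|\omega$. Since $n/q=1/q+1/s$, Hölder's inequality yields
$$h_j:=\Big(\int_{A_j}h^{q/n}\Big)^{n/q}\le C\big(bX_j+|F_j|o_j\big).$$
By (16) and (18), $\sum_jh_j\le CbM=CM^{n'}$. Finally, by Jensen's inequality,
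$$D(0,r_j)\le C\Big(\sum_{i\ge0}e^{-\delta i}h_{j+i}^{q/n}\Big)^{n/q}\le C\sum_{i\ge0}e^{-\delta i}h_{j+i}.$$
Summing over $j$ proves the proposition. ∎

## 7. Summation over centres

Consider an $\varepsilon$-system on $B_1$. Let $Q_0$ be a cube centred at $0$ of diameter $1/16$. It contains $\kappa B_1$. All cubes below are dyadic subcubes of $Q_0$.

For a cube $Q$ with centre $x_Q$, put $r_Q=16\operatorname{diam}Q$ and $B_Q=B(x_Q,r_Q)$. Then $Q'\subset Q$ implies $B_{Q'}\subset B_Q\subset B_1$. Each point lies in boundedly many balls $B_Q$ of a given radius. Write $U_Q,\Phi_Q,D_Q$ for the quantities attached to $B_Q$, and set
$$\chi_Q(y)=\Big(1-\frac{|y-x_Q|}{r_Q}\Big)_+,\qquad m_Q=\int\chi_Q\,d\mu.$$

Given $\eta>0$, call $Q$ *heavy* if $m_Q>\eta\Phi_Q^{n-1}$, and *light* otherwise. Let $E_Q$ be the set of points of $Q$ that lie in no heavy proper subcube of $Q$.

**Lemma 9.** *If $\delta$, then $\eta$, then $\varepsilon$ are chosen small enough, every cube $Q$ satisfies*
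$$\int_{E_Q}U^{2n}\le C|Q|\,U_Q^{2n}.$$

*Proof.* First let $Q$ be light, with $U_Q>0$. Since $\mu(\frac12B_Q)\le2m_Q$, Lemma 6 on $\frac12B_Q$ gives
$$\big\langle(U-4C_0U_Q)_+^q\big\rangle_{\frac18B_Q}^{1/q}\le\gamma U_Q,\qquad\gamma=\bar C(\delta+\varepsilon)^{\frac1{n-1}}+C\eta^{\frac1{n-1}}.$$

Put $C_2=4C_0+256$. The *successors* of $Q$ are the maximal cubes $Q'\subset Q$ with $U_{Q'}>C_2U_Q$. Outside them, $U\le C_2U_Q$ a.e. in $Q$. By maximality, $U_{Q'}\le4C_2U_Q$.

Since $U_{Q'}\le(r_Q/r_{Q'})^2U_Q$, each successor has $r_{Q'}\le r_Q/16$. Hence $B_{Q'}\subset\frac18B_Q$. The average of $(U-4C_0U_Q)_+^q$ over $B_{Q'}$ exceeds $U_Q^q$. By the weak type maximal inequality, the successors have total measure at most $\bar C\gamma^q|Q|$. Choose the parameters so that $\bar C\gamma^q\le\frac12(4C_2)^{-2n}$.

Repeat the construction inside each light successor, and continue. The cubes of generation $k$ have total measure at most $2^{-k}(4C_2)^{-2nk}|Q|$, and they satisfy $U_{Q'}\le(4C_2)^kU_Q$. Heavy successors do not meet $E_Q$. Therefore
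$$\int_{E_Q}U^{2n}\le\sum_{k\ge0}2^{-k}C_2^{2n}U_Q^{2n}|Q|.$$
For an arbitrary cube $Q$, apply this to its light children. ∎

From now on $\delta$ and $\eta$ are fixed. Put
$$\theta=\frac{n-\delta}{n+\delta},\qquad\nu=n(1-\theta)\in(0,1).$$
Since $\delta\le\frac12$, we have $\theta n'>1$.

**Proposition 10.** *If $\varepsilon$ is small, every $\varepsilon$-system on a ball $B$ satisfies*
$$\int_{\kappa B}h\le C\varepsilon^\nu\big(\Phi(B)^{n-1}+\mu(B)\big).$$

*Proof.* Take $B=B_1$. We have $h\le CU^n$ and $\theta n/q+(1-\theta)/2=1$. Hölder's inequality and Lemma 9 give
$$a_Q:=\int_{E_Q}h\le CD_Q^\theta\,\Phi_Q^{n(1-\theta)}\le C\Phi_Q^n.\tag{19}$$

Let $y$ be a Lebesgue point of $U^q$ and of $h+f_0$, with $U(y)>0$. As $Q$ shrinks to $y$, we have $m_Q=O(r_Q^n)$, while $\Phi_Q/r_Q\to U(y)$. So $y$ lies in only finitely many heavy cubes. Since $h=0$ where $U=0$,
$$\int_{Q_0}h\le a_{Q_0}+\sum_{Q\text{ heavy}}a_Q=a_{Q_0}+\int_{B_1}V\,d\mu,\qquad V(x)=\sum_{Q\text{ heavy}}\frac{\chi_Q(x)}{m_Q}\,a_Q.$$
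By (3) and (19), $a_{Q_0}\le C\varepsilon\Phi(B_1)^{n-1}$. It remains to prove that $V(x)\le C\varepsilon^\nu$ for each $x$.

Fix $x$, and extend $U$ by zero. The average of $U^q$ over $B(x,r)$ is at most a constant times the maximal function of $U^q$ at any point of $\partial B(x,r)$. The maximal theorem in $L^{n/q}$ therefore gives
$$\sum_{Q:\,x\in B_Q}\Phi_Q^n\le C\int_0^\infty\Phi(x,r)^n\frac{dr}r\le C\varepsilon^n.\tag{20}$$

For $M>0$, let $\mathcal F_M$ be the family of heavy cubes with $m_Q\le M\chi_Q(x)$. We claim that
$$\sum_{Q\in\mathcal F_M}D_Q\le CM^{n'}.\tag{21}$$
Every $Q\in\mathcal F_M$ satisfies $x\in B_Q$ and $\Phi_Q^{n-1}\le CM\chi_Q(x)$. If the family is nonempty, choose $Q^*\in\mathcal F_M$ maximizing $\frac12\chi_Q(x)r_Q$, and call the maximum $R$.

On $B(x,R)$ we have $\chi_{Q^*}\ge\frac12\chi_{Q^*}(x)$. Hence $B(x,R)\subset B_{Q^*}$ and $\mu(B(x,R))\le2M$. Since $(n/q-1)(n-1)\le1$, we also have
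$$\Phi(x,R)^{n-1}\le\frac{r_{Q^*}}R\,\Phi_{Q^*}^{n-1}\le CM.$$

For cubes of $\mathcal F_M$ with $4r_Q\le R$, we have $D_Q\le CD(x,r)$ whenever $2r_Q\le r\le4r_Q$. By Proposition 8, these cubes contribute at most $CM^{n'}$.

For the remaining cubes, the maximality of $R$ gives $\chi_Q(x)\le2R/r_Q$. Thus $D_Q\le C\Phi_Q^n\le C(MR/r_Q)^{n'}$. These terms sum geometrically to at most $CM^{n'}$. This proves (21).

Now group the nonzero terms of $V(x)$ by the size of $m_Q/\chi_Q(x)$. Those with ratio above $1$ contribute at most $C\varepsilon^n$, by (19) and (20). By (19)–(21) and Hölder's inequality, those with ratio in $(2^{-k-1},2^{-k}]$ contribute at most
$$C2^k\Big(\sum_{\mathcal F_{2^{-k}}}D_Q\Big)^\theta\Big(\sum_{x\in B_Q}\Phi_Q^n\Big)^{1-\theta}\le C2^{-k(\theta n'-1)}\varepsilon^\nu.$$
Since $\theta n'>1$, the sum over $k\ge0$ converges. ∎

## 8. Proof of Theorem 1

**Hölder continuity.** Take the $\varepsilon$-system on $B_1$ given by Lemma 3. For a ball $B\subset B_1$ of radius $r$, put
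$$\Psi(B)=\Phi(B)+4C_1\mu(B)^{\frac1{n-1}}.$$
By (10), $\Phi(\kappa B)\le\frac14\Psi(B)$. By Proposition 10,
$$\mu(\kappa B)\le C\varepsilon^\nu\Psi(B)^{n-1}+C\|f_0\|_{p_0}\,r^{n(1-1/p_0)}.$$
For $\varepsilon$ small it follows that
$$\Psi(\kappa B)\le\tfrac12\Psi(B)+C\|f_0\|_{p_0}^{\frac1{n-1}}r^{n'(1-1/p_0)}.$$
From here on constants may depend on $u$ and $f_0$. Iteration gives $\gamma_1\in(0,1)$ such that
$$r\langle|du|^q\rangle_{B(x,r)}^{1/q}\le\Psi(B(x,r))\le Cr^{\gamma_1}\qquad(x\in B_{1/2},\ r\le\tfrac12).$$
By Morrey's Dirichlet growth theorem, $u\in C^{0,\gamma_1}_{\rm loc}$.

**Continuity of the gradient.** This step is standard (compare [HL]). Let $f_0=0$. By (2), $|\operatorname{div}S_g(du)|\le C|du|^n$.

Take a small ball $B_r$, in coordinates where $g=\mathrm{Id}$ at its centre. Let $v_0$ minimize the Euclidean $n$-energy among $\mathbb R^K$-valued maps with the trace of $u$. It takes values in the convex hull of $u(\partial B_r)$, so $|u-v_0|\le Cr^{\gamma_1}$. Testing both equations with $u-v_0$ gives
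$$\int_{B_r}|du-dv_0|^n\le Cr^{\gamma_1}\int_{B_r}|du|^n.$$
With (9), this yields $\int_{B_\rho}|du|^n\le C((\rho/r)^n+r^{\gamma_1})\int_{B_r}|du|^n$ for $\rho\le r/2$. By iteration, $\langle|du|^n\rangle_{B_r}\le C_ar^{-a}$ for every $a>0$. Using (9) once more,
$$\big\langle|du-\langle du\rangle_{B_\rho}|^n\big\rangle_{B_\rho}\le C_ar^{-a}\big((\rho/r)^{n\gamma_0}+(r/\rho)^nr^{\gamma_1}\big).$$
Choose $\rho=r^{1+\gamma_1/(2n)}$ and $a$ small. The right side is then bounded by a constant times a positive power of $\rho$, locally uniformly in the centre. By Campanato's criterion, $du$ is locally Hölder continuous. ∎
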